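\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\CK}{\mathcal K}\newcommand{\CO}{\mathcal O}\newcommand{\CF}{\mathcal F}
\newcommand{\CX}{\mathcal X}\newcommand{\CI}{\mathcal I}\newcommand{\CM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fz}{\mathfrak z}\newcommand{\ff}{\mathfrak f}
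\newcommand{\sw}{\mathsf w}\newcommand{\sfc}{\mathsf c}\newcommand{\sfp}{\mathsf p}
\newcommand{\sH}{\mathsf H}\newcommand{\ee}{\mathbf e}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\len}{len}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\AJ}{AJ}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sel}{Sel}

\begin{document}
\title{The $p$-converse Theorem and the Tamagawa Number Formula\\ for Self-dual Hecke Characters of Arbitrary Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\psi$ be a self-dual Hecke character of an imaginary quadratic field, of any Archimedean type and conductor, and let $p$ be any prime. We prove that the Selmer rank of $\psi$ is $1$ exactly when the root number is $-1$ and the Heegner cycle has nonzero $p$-adic Abel--Jacobi class. In that case we prove the $p$-part of the Bloch--Kato formula for $L'(\psi,1)$, with the regulator computed from the Heegner cycle. The Selmer class is allowed to have zero localization at $p$. For type $(-1,0)$ this contains the converse theorem of Fan and Wan. The proof compares elliptic units and Heegner cycles through derivatives of Mazur--Tate elements.
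\end{abstract}

\section{Introduction}
\subsection{Background}
Let $\CK$ be an imaginary quadratic field with quadratic character $\chi_\CK$. A Hecke character $\psi$ of $\CK$ is \emph{self-dual} if it has Archimedean type $(-k,k-1)$ for some $k\geq1$ and restricts to $\chi_\CK|\cdot|^{-1}$ on the id\`eles of $\Q$. Then $L(\psi,s)=L(f,s+k-1)$ for a CM newform $f$ of weight $2k$ on some $\Gamma_0(N)$. The Bloch--Kato conjecture \cite{BK,FPR} predicts the order of $L(\psi,s)$ at $s=1$, and also the valuation of the leading coefficient at each prime $p$.

For $k=1$, Fan and Wan \cite[Theorem 1.1]{FW} proved at every $p$ that Selmer rank $1$ implies analytic rank $1$. Still for $k=1$, the leading coefficient is known at every prime in rank $0$, by Burungale--Flach \cite{BF}. In rank $1$ it was determined under conditions on $p$ in \cite{PR,Ru91,LLT}. Castella \cite{Ca} treats CM abelian varieties of rank $1$, and obtains related results in higher weight, at primes split in $\CK$. For elliptic curves over $\Q$, the converse theorem and the exact formula at all primes have been announced by OpenAI \cite{OA1,OA2}.

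For $k>1$ there are two obstacles to an exact formula in rank $1$. The $p$-adic Gross--Zagier formulae \cite{Ne95,BN} need $f$ to have finite slope at $p$. Moreover, descent from a main conjecture needs the $p$-adic height, or the localization at $p$, of a Selmer class to be nonzero. For rational points such statements come from transcendence theory (see \cite{BSW}), which is not available for cycles. We remove both obstacles.

\subsection{Main Results}\label{main results}
We first fix the terms of the formula. Let $\psi_0$ be the norm twist of $\psi$ of type $(1-2k,0)$. Choose bases $\gamma$ and $\omega$, over a number field, of its Betti realization $V(\psi_0)$ and its de Rham realization $S(\psi_0)$, as defined in \cite[15.8]{Ka}. Define the period $\Omega$ by
\[\mathrm{per}(\omega)=(2\pi i)^{k-1}\Omega\,\gamma .\]
Let $L/\Q_p$ be a large finite extension with integers $\CO$ and uniformizer $\varpi$. Put
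\[T=\mathrm{Ind}_\CK^\Q\big(\CO\gamma(k)\big),\quad V=T\otimes L,\quad T^*=\Hom(T,\CO(1)),\quad A=T\otimes L/\CO,\quad A^*=T^*\otimes L/\CO.\]
The \emph{Selmer rank} of $\psi$ is $\dim H^1_f(\Q,V)$. Let $\Sha$ be the Bloch--Kato Selmer group $\Sel(A^*)$ modulo its maximal divisible subgroup. Write $\exp^*H^1(\Q_p,T)=\varpi^{n_p}\CO\omega$, and let $P_p^{-1}$ be the Euler factor of $L(\psi,s)$ at $p$, evaluated at $s=1$. The valuations of the local Tamagawa numbers are
\[t_q=\len H^0(\Q_q,A^*)\quad(q\mid N,\ q\ne p),\qquad t_p=\len H^0(\Q_p,A^*)+n_p-\ord P_p .\]

Choose an imaginary quadratic field $E$, of discriminant $-\delta$ and character $\eps$, in which all primes dividing $2Np$ split. If the root number is $-1$ we also require $L(f\otimes\eps,k)\neq0$, which is possible by \cite{BFH}. In that case let $Y$ be the $f$-component of the Heegner cycle of $E$ and $\hat h(Y)$ its height over $\Q$ (Subsection \ref{Heegner}). Gross--Zagier and Zhang proved that
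\begin{equation}\label{GZZ}
L'(f,k)=\sfc\cdot\hat h(Y),\qquad
\sfc=\frac{2\,(f,f)}{C\cdot L(f\otimes\eps,k)},\qquad C=\frac{(2k-2)!\sqrt\delta}{2^{4k-1}\pi^{2k}} .
\end{equation}
Identify $V$ with the $f$-part of the cohomology of the Kuga--Sato variety. Then $Y$ has an Abel--Jacobi class $y\in H^1(E,V)$, and Poincar\'e duality turns it into $y^*\in H^1(E,T^*\otimes L)$. The tensor $y\otimes y^*$ does not depend on the identification. If $y$ spans $H^1_f(\Q,V)$, let $\ind(y)$ be the integer $n$ such that $\varpi^{-n}y$ generates $H^1_f(\Q,T)$ modulo torsion. Define $\ind(y^*)$ in the same way from $T^*$.

\begin{theorem}\label{main}
Let $\psi$ be a self-dual Hecke character of $\CK$, of any Archimedean type, and let $p$ be any prime. The Selmer rank of $\psi$ is $1$ if and only if the root number is $-1$ and $y\neq0$. In that case $y$ spans $H^1_f(\Q,V)$, and the coefficient $\sfc$ in $L'(\psi,1)=\sfc\cdot\hat h(Y)$ satisfies
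\begin{equation}\label{TNC}
\ord(\sfc/\Omega)+\ind(y)+\ind(y^*)=\len\Sha+\sum_{q\mid Np}t_q-\len H^0(\Q,A)-\len H^0(\Q,A^*).
\end{equation}
\end{theorem}

Formula \eqref{TNC} is the $p$-part of the Bloch--Kato formula, with regulator $\hat h(Y)/\varpi^{\ind(y)+\ind(y^*)}$. The prime $p$ may be split, inert or ramified, may equal $2$, and may divide the conductor.

If $k=1$, then $y\neq0$ is equivalent to $\hat h(Y)\neq0$, and hence to $L'(\psi,1)\neq0$. We thus recover \cite[Theorem 1.1]{FW} without using it, and Selmer rank $1$ at one prime gives \eqref{TNC} at every prime. In general the hypothesis holds almost always.

\begin{corollary}\label{almost all}
Fix $p$ and an integer $M\geq1$. Among the self-dual characters of $\CK$ of all Archimedean types, with root number $-1$ and conductor dividing $Mp^\infty$, all but finitely many have Selmer rank $1$ and satisfy \eqref{TNC}.
\end{corollary}

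\begin{remark}
For $k>1$ the theorem falls short of the full conjecture in two respects. First, we do not prove that $y\ne0$ implies $\hat h(Y)\neq0$. So $L'(\psi,1)\neq0$ remains equivalent to the non-vanishing of the height of $Y$. Second, $\Omega$ and $t_p$ belong to the motive of $\psi$, while $Y$ lies on a Kuga--Sato variety. We use that the two motives have the same Galois representation, but we construct no correspondence between them and do not bound their Chow groups.
\end{remark}

\subsection{Strategy and New Ideas}
We twist by Dirichlet characters of $p$-power order and prime conductor $\ell$, and compute the derivative of the Mazur--Tate element \cite{MT} in two ways. The characters are trivial at $p$, so the local nature of $\psi$ at $p$ plays no role.

The first computation is a tame Gross--Zagier formula (Proposition \ref{tameGZ}). It is modelled on the $p$-adic formulae of Perrin-Riou \cite{PR} and Nekov\'a\v r \cite{Ne95}, with $\ell$ in place of $p$. The kernel and the treatment of its coefficients at powers of $\ell$ follow their method. The local term at $\ell$ is simpler here, because it depends only on the reductions of the cycles.

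The second computation (Proposition \ref{descent}) uses elliptic units. If the Selmer class has nonzero localization at $p$, it is a tame form of Rubin's formula \cite{Ru92}; compare \cite{BKS}. Otherwise the elliptic unit class at $\psi$ is zero. We then deform in the cyclotomic and the tame direction together, and read off the tame derivative from the cyclotomic main conjecture.

Limits of tame deformations, and the choice of a limiting Frobenius element that makes the resulting pairing nonzero, are the main device of \cite{OA1}, as explained by Burungale--Tian \cite{BT}. Limit cohomology along an ultrafilter is used in Sweeting \cite{Sw}. We let the Frobenius element tend to one that acts trivially on $V$. Both computations then acquire a pole, and comparing residues gives an exact identity between $y\otimes y^*$ and the zeta element (Theorem \ref{zeta}).

\subsection{Notations and conventions}
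Fix an isomorphism $\C\cong\bar\Q_p$, and put $\ee(z)=e^{2\pi iz}$ and $\zeta_m=\ee(1/m)$. The $\zeta_{p^n}$ give a basis of $\Z_p(1)$. We enlarge $L$ whenever finitely many numbers are needed in it. We normalize $\ord\varpi=1$, and $\len$ is the length over $\CO$. Let $S$ be the set of primes dividing $Np$, and $G_S$ the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$. We do not track signs that depend on conventions, and write $\pm$ for them.

In Sections \ref{analytic}--\ref{duality}, $f$ is \emph{any} newform of weight $2k$ on $\Gamma_0(N)$ with $N\geq3$. The field $E$ and the constant $\sfc$ are as above.

We write modular forms of weight $2k$ as $h=a_0+\sum_{m\geq1} m^{k-1}a_m(h)\ee(mz)$. The operators $U_\ell$ and $V_\ell$ replace $a_m$ by $a_{m\ell}$ and $a_{m/\ell}$, and $T_m$ is the usual Hecke operator divided by $m^{k-1}$. For a prime $\ell\nmid N$, let $w_\ell$ be the Atkin--Lehner involution at level $N\ell$. The trace to level $N$ is $\Tr=1+U_\ell w_\ell$. On forms of level $N$,
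\begin{equation}\label{operators}
T_\ell=U_\ell+\ell V_\ell,\qquad w_\ell=\ell V_\ell,\qquad \Tr=\ell+1,\qquad \Tr\circ\, U_\ell=\ell T_\ell .
\end{equation}
Petersson products are $\int h\bar h'y^{2k-2}dx\,dy$ over a fundamental domain. For $h$ of level $N$ we put $\pi_f(h)=(h,f)/(f,f)$.

\section{Mazur--Tate elements and the Rankin--Selberg kernel}\label{analytic}
In this section $\ell\nmid 2N$ is a prime with $\ell\equiv1\pmod\delta$, and $G_\ell=(\Z/\ell)^\times/\{\pm1\}$.

\subsection{Mazur--Tate elements}
Put
\[\mu(r)=\frac{(2\pi)^k}{(k-1)!}\int_0^\infty f(r+iy)y^{k-1}dy,\qquad
\Theta_\ell(f)=\sum_{a\in(\Z/\ell)^\times}\mu(a/\ell)[a]\in\C[G_\ell].\]
With $\tau$ denoting the Gauss sum, one has
\begin{equation}\label{interpolation}
\chi(\Theta_\ell(f))=\tau(\chi)L(f,\bar\chi,k)\quad(\chi\neq1),\qquad \mathbf 1(\Theta_\ell(f))=(a_\ell(f)-2)L(f,k).
\end{equation}
The number $\ell^{k-1}\mu(a/\ell)$ is a fixed multiple of $\int_{a/\ell}^{i\infty}f(z)(\ell z-a)^{k-1}dz$. Integral modular symbols form a finitely generated group. So for $\ell\neq p$ the coefficients of $\Theta_\ell(f)$ lie in a bounded subset of $L$ independent of $\ell$. The same holds for $f\otimes\eps$.

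\subsection{The kernel}
For positive integers $a,b,c,d$ with $\delta\mid ab+Ncd$, put
\[\sw_0(a,b,c,d)=\sum_{\substack{t\in(\Z/\delta)^\times\\ c\equiv ta,\ b\equiv-Ntd}}\eps(t),\qquad
\sw=\sw_0\cdot P_{k-1}\Big(\frac{ab-Ncd}{ab+Ncd}\Big),\]
where $P_{k-1}$ is the Legendre polynomial. It satisfies
\begin{equation}\label{Legendre}
(x+x')^{k-1}P_{k-1}\Big(\frac{x-x'}{x+x'}\Big)=\sum_j(-1)^j\binom{k-1}j^2x^{k-1-j}x'^{\,j}.
\end{equation}

\begin{lemma}\label{weight}
We have $\sw(b,a,d,c)=-\sw(a,b,c,d)$. If $\eps=\eps_1\eps_2$ with coprime conductors and $\eps_2$ has conductor $\gcd(c,\delta)$, then $\sw_0=\eps_1(ac)\eps_2(-Nbd)$.
\end{lemma}
\begin{proof}
For the first claim substitute $t\mapsto-1/(Nt)$ and use $\eps(-N)=-1$. For the second, factor the sum over the primes $q\mid\delta$. If $q\nmid c$, the first congruence implies the second, and the factor is $\eps_q(ac)$. If $q\mid c$ and $q\mid a$, the factor is $\eps_q(-Nbd)$. If $q\mid c$ and $q\nmid a$, the factor is $0$, and so is $\eps_q(-Nbd)$ because $q\mid b$.
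\end{proof}

\begin{proposition}\label{kernel}
There is a form $\mathbf G\in M_{2k}(\Gamma_0(N\ell))\otimes\C[G_\ell]$ with
\[a_m(\mathbf G)=\sum_{ab+Ncd=m\ell\delta,\ \ \ell\nmid abcd}\sw(a,b,c,d)\,[c/d].\]
If $L(f,k)=0$, then
\[\pi_f\big(\Tr(U_\ell+1)\mathbf G\big)=\frac{\ell\,C}{(f,f)}\,[N\delta]\,\Theta_\ell(f)\,\Theta_\ell(f\otimes\eps).\]
\end{proposition}
\begin{proof}
We argue for each character $\chi$ of $G_\ell$. Let $G_\chi$ be the corresponding series, with zero constant term. Lemma \ref{weight} gives $G_{\bar\chi}=-G_\chi$. In particular both sides vanish for $\chi=1$. Let $\chi\neq1$.

Let $\varphi$ be an odd periodic function on $\Z^2$, of period $\delta\ell$ in the second variable. Hecke's series $\sum'\varphi(v)(v_1z+v_2)^{-1}|v_1z+v_2|^{-2s}y^s$ takes at $s=0$ the value
\[E_\varphi=\text{const}-\frac{4\pi i}{\delta\ell}\sum_{a,b\geq1}\hat\varphi(a,b)\,\ee\Big(\frac{abz}{\delta\ell}\Big),\qquad
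\hat\varphi(a,b)=\sum_{x\bmod\delta\ell}\varphi(a,x)\,\ee\Big(\frac{bx}{\delta\ell}\Big).\]
The constant is zero if $\varphi(0,\cdot)$ and $\hat\varphi(\cdot,0)$ vanish. Put $D=(2\pi i)^{-1}\partial_z$. The Rankin--Cohen bracket
\[[F,F']=\sum_j(-1)^j\binom{k-1}j^2D^{k-1-j}F\cdot D^jF'\]
is $\mathrm{SL}_2(\mathbb R)$-equivariant from pairs of smooth functions of weight $1$ to weight $2k$.

For row vectors $v,v'\in\Z^2$ define
\[\Psi(v,v')=\mathbf 1_{N\mid v_1'}\cdot\sum_{\substack{t\in(\Z/\delta)^\times\\ v'\equiv tv\ (\delta)}}\eps(t)\cdot
\bar\chi(v_1)\chi(v_2)\chi(v_1')^2\,\mathbf 1_{\ell\mid v_2'} .\]
It is odd in each variable. It is invariant under the group $\Gamma$ of matrices in $\Gamma_0(N)$ that are diagonal modulo $\ell$. Write $\Psi=\sum\varphi\otimes\varphi'$ and put $\Phi=\sum[E_\varphi,E_{\varphi'}]\in M_{2k}(\Gamma)$.

\emph{Fourier expansion.} The transform of $\Psi$ at $((a,b),(Nc,d))$ is
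\[\delta\,\sw_0(a,b,c,d)\,\tau(\chi)\chi(\delta)\bar\chi(ab)\chi(Nc)^2,\]
and it vanishes unless $\delta\mid ab+Ncd$. The series in $v$ have no constant term. The constant terms of the series in $v'$ contribute only non-integral exponents, since $\ell\nmid ab$. For an integral exponent we have $ab\equiv-Ncd\pmod\ell$. Using \eqref{Legendre} we find
\begin{equation}\label{expansion}
\frac1\ell\sum_{j\bmod\ell}\Phi(z+j)=-\frac{16\pi^2}{\delta\ell^2}\,\tau(\chi)\chi(N\delta)\,G_\chi .
\end{equation}
The sum over $j$ is the trace from $\Gamma$ to $\Gamma_0(N\ell)$, so $G_\chi$ is modular.

\emph{Unfolding.} Put $h=(w_\ell U_\ell w_\ell+1)f$. Then $(\Tr(U_\ell+1)G_\chi,f)=(G_\chi,h)$ and $w_\ell h=\ell f+\ell V_\ell f$. Choose $\gamma_0\in\mathrm{SL}_2(\Z)$ congruent to $1$ modulo $N\delta$ and to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ modulo $\ell$. It normalizes $\Gamma$ and sends $h$ to $\ell^{-k}(w_\ell h)(z/\ell)$. It changes the factor of $\Psi$ at $\ell$ into $\chi(v_1)\bar\chi(v_2)\chi(v_2')^2\mathbf 1_{\ell\mid v_1'}$.

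In computing $(\Phi|\gamma_0,h|\gamma_0)$ we may impose $\gcd(v_2',N)=1$. Indeed, by M\"obius inversion this changes $\Phi|\gamma_0$ by forms of lower level at a prime dividing $N$, and $f$ is new. The vectors $v'$ that remain are $j\cdot(0,1)\sigma$, with $j\geq1$ prime to $N\delta\ell$ and $\sigma\in\left(\begin{smallmatrix}1&\ell\Z\\0&1\end{smallmatrix}\right)\backslash\Gamma$. For $v'=(0,j)$ the function of $v$ is $\eps\chi^2(j)\,\mathbf 1_{\delta\mid v_1}\chi(v_1)\eps\bar\chi(v_2)$. Its Eisenstein series is $\eps\chi^2(j)F$, where
\[F=\beta\sum_{n\geq1}\chi(n)r(n)\ee(nz/\ell),\qquad r(n)=\sum_{b\mid n}\eps(b),\qquad
\beta=-\frac{4\pi i}{\delta\ell}\tau(\eps\bar\chi)\chi(\delta)=\frac{4\pi\tau(\bar\chi)}{\ell\sqrt\delta}.\]
Hence $(\Phi,h)$ is the value at $s=0$ of
\[2L^{(N\ell)}(1+2s,\eps\chi^2)\int_0^\infty\!\!\int_0^\ell[F,y^s]\,\overline{\ell^{-k}(w_\ell h)(z/\ell)}\,y^{2k-2}dx\,dy .\]
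Each term of the bracket gives the Rankin product $L(f,\chi,k+s)L(f,\eps\chi,k+s)$ times a gamma factor regular at $s=0$. The terms in which $y^s$ is differentiated also carry a factor $s$, and disappear. Therefore
\[(\Phi,h)=2\ell^2\beta\,\frac{(2k-2)!}{(4\pi)^{2k-1}}\,L(f,\chi,k)L(f,\eps\chi,k).\]
Combining this with \eqref{expansion} and $\tau(\chi)\tau(\bar\chi)=\ell$ gives
\[(G_\chi,h)=-\ell\,C\,\bar\chi(N\delta)\tau(\bar\chi)^2L(f,\chi,k)L(f,\eps\chi,k).\]
Now replace $\chi$ by $\bar\chi$ and use \eqref{interpolation}.
\end{proof}

\section{Tame Gross--Zagier formula}
\subsection{Heegner cycles}\label{Heegner}
Let $\CX/\Q$ be the compact modular curve of full level $N$. Let $\CF$ be the direct image on $\CX$ of the sheaf $\mathrm{Sym}^{2k-2}(R^1\pi_*L)(k-1)$ of the universal elliptic curve. We view it inside the cohomology of the fibres of the Kuga--Sato variety, with their intersection form. All pairings and heights on $\CX$ and on the Kuga--Sato variety are divided by the degree of $\CX\to X_0(N)$.

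The space $W=H^1(\CX_{\bar\Q},\CF)(1)$ has an alternating pairing $e:W\times W\to L(1)$. It is a direct sum of two-dimensional representations attached to cusp forms, pure of weight $-1$. Let $V\subset W$ be the $f$-part at level $\Gamma_0(N)$. Arithmetic Frobenius at $\ell\nmid Np$ has trace $a_\ell(f)$ and determinant $\ell$ on $V$. As $f\neq f\otimes\eps$, the restriction of $V$ to $G_E$ is absolutely irreducible.

A point $x$ with CM by an order of $E$ carries a vector $b_x\in\CF_x$. It is the class of the CM cycle built from the graph of $\sqrt{-\delta}$, scaled to have self-intersection $(-1)^{k-1}$. The correspondences $T_m$ carry these vectors to one another. Take the sum of the conjugates over $E$ of a Heegner point of discriminant $-\delta$ on $X_0(N)$, pull it back to $\CX$, and attach the vectors $b_x$. If $k>1$, call the resulting divisor with coefficients both $\fc$ and $\fd$. If $k=1$, obtain $\fc$ and $\fd$ of degree zero by subtracting multiples of the pull-backs of the cusps $\infty$ and $0$.

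In both cases $\fc$ and $\fd$ have the same class $y_0=\AJ(\fc)\in H^1(E,W)$. Apply to the corresponding cycle a real combination of the $T_m$, $(m,N)=1$, that projects onto $f$. The result is $Y$, and its class $y$ is the projection of $y_0$ to $H^1(E,V)$. We let $\hat h(Y)$ be half of its height over $E$ in the sense of \cite{GZ,Zh}. Complex conjugation $\rho$ acts on $y_0$ as $\pm w_N$, so $y^\rho=\pm y$.

Put $\CI=\{m\geq1:(m,Np)=1,\ \eps(m)=-1\}$. For a place $v\nmid N$ of $E$, of residue degree $f_v$, let $i_v$ be the local intersection number of the corresponding cycles.

\begin{theorem}[Gross--Zagier \cite{GZ} for $k=1$, Zhang \cite{Zh} for $k>1$]\label{intersection}
If the root number is $-1$, then \eqref{GZZ} holds. For $m\in\CI$ the supports of $\fc$ and $T_m\fd$ are disjoint, and for every prime $q\nmid N$,
\[\sum_{v\mid q}f_v\,i_v(\fc,T_m\fd)=\pm\sum_{ab+Ncd=m\delta}\sw(a,b,c,d)\ord_q(c/d),\]
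with a sign independent of $m$ and $q$.
\end{theorem}

In \cite[V.1]{GZ} and \cite[\S4]{Zh} the finite part of the height is written, for each ideal class $\mathcal A$ and up to sign, as
\[\sum_{0<n<m\delta/N}r_{\mathcal A}(m\delta-nN)\,P_{k-1}\Big(1-\frac{2nN}{m\delta}\Big)\sum_{cd=n}\eps_1(c)\eps_2(-Nd)\chi_{\eps_1,\eps_2}(\mathcal A)\log(d/c).\]
Here $\eps_1,\eps_2$ are as in Lemma \ref{weight} and $\chi_{\eps_1,\eps_2}$ is their genus character. Our form follows from that lemma and the identity $\sum_{\mathcal A}r_{\mathcal A}(n)\chi_{\eps_1,\eps_2}(\mathcal A)=\sum_{ab=n}\eps_1(a)\eps_2(b)$, on taking the coefficient of $\log q$.

\subsection{Auxiliary primes}\label{primes}
Let $\Q'$ be the maximal extension of $\Q$ unramified outside $Np\delta\infty$. Put
\[F_1=\Q\big(\mu_{\delta p^\infty},\,q^{1/p^\infty}:q\in S\big),\qquad F_2=F_1(W).\]
Note that $E\subset F_1$. Call $g\in\Gal(\Q'/F_1)$ \emph{regular} if $g-1$ is invertible on $W$. Fix cocycles representing the classes in $H^1(\Q'/E,W)$, linearly in the class. For regular $g$ put
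\[\alpha(g)=\det(g-1\mid V),\qquad \sfp_g(u,x)=e\big((g-1)^{-1}u(g),\,x(g)\big).\]
From now on $O(1)$ denotes a quantity bounded independently of $g$. Since $g$ preserves $e$, another choice of cocycles changes $\sfp_g(u,x)$ by $O(1)$.

\begin{lemma}\label{Chebotarev}
\textup{(i)} There is $\sigma_0\in\Gal(\Q'/F_1)$ acting on $W$ as $\exp\xi$, with $\xi$ invertible.

\textup{(ii)} If $x_1,\dots,x_n$ is a basis of $H^1(\Q'/E,V)$, then the homomorphism $(x_j):\Gal(\Q'/F_2)\to V^n$ has Zariski dense image.
\end{lemma}
\begin{proof}
(i) Let $\mathfrak g\supset\mathfrak h$ be the Lie algebras of the images of $G_\Q$ and $G_{F_1}$ on $W$. As $W$ is semisimple, $\mathfrak g$ is reductive. So $\mathfrak g/\mathfrak h$ is reductive and solvable, hence abelian, and it comes from the cyclotomic extension.

Suppose no element of $\mathfrak h$ is invertible on $W$. Then the determinant vanishes identically on $\mathfrak h$ for some two-dimensional constituent $W'$. The trace vanishes too, so the ideal $\mathfrak h$ acts on $W'$ by nilpotent elements, and hence by zero. Being Hodge--Tate, $W'$ is then potentially a sum of integral powers of the cyclotomic character. This contradicts its odd weight.

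(ii) The $L$-span of the image is stable under $G_E$. If it were proper, absolute irreducibility would give a nonzero class in $H^1(F_2/E,V)$. This group is zero. Indeed $\Gal(F_2/E(W))$ is commensurable with a subgroup of $\Z_p(1)^{S}$, so it has no nonzero equivariant map to $V$. Also $H^1(\mathfrak g,V)=0$, because $\mathfrak g$ is reductive and $V$ is semisimple without invariants. Finally, a subgroup that spans an $L$-vector space is Zariski dense in it.
\end{proof}

Given a regular $g$, choose distinct primes $\ell=\ell_i$ with Frobenius elements $\phi=\phi_i$ tending to $g$. We take $\phi_i$ to fix $\mu_{2\delta p^i}$ and the $q^{1/p^i}$ for $q\in S$. Define $\lambda=\lambda_i:G_\ell\to\Z/p^i$ by
\begin{equation}\label{lambda}
a^{(\ell-1)/p^i}\equiv\zeta_{p^i}^{\lambda(a)}
\end{equation}
modulo the place that defines $\phi$. Thus $\lambda(a)$ is the value at $\phi$ of the Kummer cocycle of $a$, and $\lambda(q)=0$ for $q\in S$.

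Limits in $i$ are taken along a fixed non-principal ultrafilter, so that bounded sequences in $L$ converge. Lift the values of $\lambda$ to $\Z$ and put $\partial(\sum\theta_a[a])=\sum\theta_a\lambda(a)$. On bounded sequences of group ring elements, $\lim\partial$ satisfies the Leibniz rule with respect to the augmentation. Put
\[\Theta'(g)=\lim\partial\,\Theta_{\ell_i}(f).\]

\subsection{Mixed extensions}
In this subsection and the next, $\equiv$ means that the difference tends to $0$ as $i\to\infty$, uniformly in the divisors and the indices $m$ involved.

Let $\fa$ be $\fc$ or $\fc^\rho$. Let $\fb$ be a linear combination of the $T_m\fd$, respectively of the $T_m\fd^\rho$, with $m\in\CI$ and bounded coefficients. Take the subquotient of $H^1(\CX_{\bar\Q}-|\fa|,\,|\fb|;\,\CF)(1)$ given by pull-back along $\fa$ and push-out along $\fb$. It is a representation $\CM(\fa,\fb)$ of $G_E$ with graded pieces $L(1)$, $W$, $L$. In a splitting, $\sigma\in G_E$ acts by
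\[\begin{pmatrix}\chi_{\rm cyc}(\sigma)&\pm e(b(\sigma),\sigma\,\cdot)&c(\sigma)\\0&\sigma&a(\sigma)\\0&0&1\end{pmatrix},\]
where $a$ and $b$ are cocycles for $\AJ(\fa)$ and $\AJ(\fb)$.

The same construction with a lattice in $\CF$ gives a lattice in $\CM(\fa,\fb)$. The only denominators come from $\fa$, from $\fb$, and from the torsion in the cohomology of $\CX_{\bar\Q}$. So we may take $a,b,c$ bounded independently of $\fb$.

If $\AJ(\fb)=0$, a bounded change of splitting makes $b=0$, because $W^{G_E}=0$. Then $c$ is the Kummer cocycle of an element $u(\fa,\fb)\in E^\times\otimes L$ with bounded valuations. The comparison of local heights with intersection numbers \cite[II.1--II.2]{Ne95} says that
\begin{equation}\label{local height}
\ord_vu(\fa,\fb)=\pm i_v(\fa,\fb)\qquad(v\nmid Np).
\end{equation}

In general, choose a lift $\tilde1\in\CM(\fa,\fb)$ of $1$ with $(\phi-1)\tilde 1\in L(1)$, bounded in terms of $g$. Put $s(\fa,\fb)=(\phi-1)\tilde1\in L$. Another such lift changes this by a bounded multiple of $\ell-1$. So up to $\equiv$ the number $s(\fa,\fb)$ is well defined and linear in $\fb$. Taking $\tilde 1=(0,-(\phi-1)^{-1}a(\phi),1)$, we see that for fixed $\fb$
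\begin{equation}\label{polar}
\lim s(\fa,\fb)=\pm\sfp_g\big(\AJ(\fa),\AJ(\fb)\big)+O(1).
\end{equation}
For $m\in\CI$ put $s(m)=s(\fc,T_m\fd)+s(\fc^\rho,T_m\fd^\rho)$.

\begin{lemma}\label{at ell}
Let $m\in\CI$ be prime to $\ell$ and let $t\geq0$. The supports of $\fc$ and $T_{m\ell^t}\fd$ have disjoint reductions above $\ell$, and $s(m\ell^t)\equiv(t+1)s(m)$.
\end{lemma}
\begin{proof}
As $\ell$ splits in $E$, the CM points have ordinary reduction. Homomorphisms between the reductions of curves with CM by $\CO_E$ lift to characteristic zero, and none has degree $m$ since $\eps(m)=-1$. The cusps stay distinct from each other and from the CM points. This proves the disjointness for $t=0$.

By the Eichler--Shimura relation, $T_{\ell^t}$ multiplies an $\mathbb F_\ell$-rational divisor on $X_0(N)$ by $1+\ell+\dots+\ell^t$. The reduction of $b_x$ depends only on the reduction of $x$, because the action of $E$ on the formal group determines the sign of $\sqrt{-\delta}$. So $T_{m\ell^t}\fd$ and $(1+\dots+\ell^t)T_m\fd$ have the same reduction and the same reduced support.

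It remains to see that $\CM(\fa,\fb)$, with its lattice and the action of $\phi$, depends only on the reductions of $\fa$ and $\fb$. Carry out its construction on the smooth model of $\CX$ over $\bar\Z_\ell$, using the sections through the points of $\fa$ and $\fb$. The result maps to the corresponding objects on both geometric fibres. By base change these maps are isomorphisms on the three graded pieces, as $\CF$ is tamely ramified at the cusps. Hence they are isomorphisms.
\end{proof}

\subsection{The formula}
\begin{proposition}\label{tameGZ}
Let $g$ be regular. If the root number of $f$ is $-1$, then
\[\Theta'(g)/\alpha(g)=\pm\sfc\cdot\sfp_g(y,y)+O(1).\]
If the root number is $+1$ and $L(f,k)=0$, then $\Theta'(g)=0$.
\end{proposition}
\begin{proof}
In the second case the functional equation says that $[a]\mapsto[a]^{-1}$ sends $\Theta_\ell(f)$ to $[N]\Theta_\ell(f)$. The augmentation is zero, so $\Theta'(g)=-\Theta'(g)$. Assume now that the root number is $-1$.

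\emph{Step 1: coefficients in $\CI$.} Suppose $h\in M_{2k}(\Gamma_0(N))$ has $a_m(h)=0$ for all $m\in\CI$. Then $a_m(h)=\eps(m)a_m(h)$ for all $m$ prime to $Np\delta$. The eigensystem of $f$ occurs on the left with coefficient $\pi_f(h)$. It does not occur on the right, since $f\otimes\eps$ has level $N\delta^2$. So $\pi_f(h)=0$. Thus $\pi_f$ is a fixed finite linear combination of the $a_m$ with $m\in\CI$.

Choose $m_j\in\CI$ such that the $T_{m_j}y_0$ form a basis of the span of the $T_my_0$, $m\in\CI$. By the duality between cusp forms and the Hecke algebra, there are $h_j\in S_{2k}(\Gamma_0(N),L)$ with
\begin{equation}\label{hj}
T_my_0=\sum_ja_m(h_j)T_{m_j}y_0\quad(m\in\CI),\qquad\text{and hence}\qquad y=\sum_j\pi_f(h_j)T_{m_j}y_0 .
\end{equation}

\emph{Step 2: modularity.} Extend $\lambda$ to $\Q^\times$ by ignoring powers of $\ell$, and put
\[I(m)=\sum_{ab+Ncd=m\delta}\sw(a,b,c,d)\lambda(c/d)\qquad(m\in\CI).\]
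The weights here are $p$-integral by \eqref{Legendre}. The divisor $\fb=T_m\fd-\sum a_m(h_j)T_{m_j}\fd$ has bounded coefficients and zero class. Let $u=u(\fc,\fb)$, which is a unit above $\ell$. By \eqref{lambda},
\[s(\fc,\fb)+s(\fc^\rho,\fb^\rho)\equiv\lambda(uu^\rho)\equiv\sum_{q\nmid Np\ell}\ord_q(uu^\rho)\lambda(q).\]
Now apply \eqref{local height} and Theorem \ref{intersection}. For a fixed sign $\eta$, the numbers $H(m)=s(m)-\eta I(m)$ satisfy
\[H(m)\equiv a_m(\tilde H)\quad(m\in\CI),\qquad\text{where}\quad\tilde H=\sum_jH(m_j)h_j .\]
The $I(m_j)$ are integral, and $V$ is orthogonal to the other Hecke components. So \eqref{polar}, \eqref{hj} and $y^\rho=\pm y$ give
\begin{equation}\label{piH}
\lim\pi_f(\tilde H)=\pm2\,\sfp_g(y,y)+O(1).
\end{equation}

\emph{Step 3: powers of $\ell$.} Fix $m\in\CI$ prime to $\ell$. For $t\geq1$ let $B_t$ be the part of $I(m\ell^t)$ with $\ell\nmid abcd$. Then $B_{t+1}=a_{m\ell^t}(\partial\mathbf G)$. Since $\ell\equiv1\pmod\delta$, multiplying a variable by $\ell$ does not change $\sw_0$.

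Group the terms of $I(m\ell^t)$ according to $n=\ord_\ell(ab)$ and $n'=\ord_\ell(cd)$. The powers of $\ell$ can be distributed among $a,b,c,d$ in $(n+1)(n'+1)$ ways. Either $n=n'<t$, and these terms give $(n+1)^2B_{t-n}$. Or $\min(n,n')=t$, and the multiplicity is $(t+1)^2+(t+1)|n-n'|$. In the second case, division by $\ell^t$ gives a set of terms independent of $t$. Hence, for some $B_0$ and $B'$,
\[\sum_{t\geq0}I(m\ell^t)Z^t=\frac{1+Z}{(1-Z)^3}\sum_{t\geq0}B_tZ^t+\frac{B'}{(1-Z)^2}.\]
By Lemma \ref{at ell}, $\sum s(m\ell^t)Z^t\equiv s(m)/(1-Z)^2$. Multiply both series by $(1-Z)^3$ and compare the coefficients of $Z^{t+2}$ for $t\ge0$. At every index in $\CI$ we obtain
\[-\eta(U_\ell+1)\partial\mathbf G\equiv(U_\ell^2-3U_\ell+3-V_\ell)\tilde H\equiv(U_\ell-1)(T_\ell-2)\tilde H .\]
The second congruence follows from \eqref{operators} and $\ell\equiv1$.

\emph{Step 4: projection to $f$.} Let $\Delta$ be the difference of the two outer forms. Let $\flat$ be the operator that keeps only the coefficients with index in $\CI$. It is a combination of the depletion at $Np\delta$ and its twist by $\eps$. As $\eps(\ell)=1$, it commutes with $U_\ell$ and $w_\ell$ \cite[\S3]{AL}.

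At a level exactly divisible by $\ell$, the involution $w_\ell$ preserves forms with coefficients in $\Z[1/\ell]$ \cite[Theorem A.1]{Co}. So $\Delta^\flat\equiv0$ implies $(\Tr\Delta)^\flat\equiv0$, and Step 1 gives $\pi_f(\Tr\Delta)\equiv0$.

We have $a_\ell(f)-2\to-\alpha(g)$. Proposition \ref{kernel} and \eqref{interpolation} give
\[\lim\pi_f\big(\Tr(U_\ell+1)\partial\mathbf G\big)=-\frac{C\,L(f\otimes\eps,k)}{(f,f)}\,\alpha(g)\Theta'(g)=-\frac2\sfc\,\alpha(g)\Theta'(g).\]
By \eqref{operators}, the other form contributes $\alpha(g)^2\lim\pi_f(\tilde H)$. Now use \eqref{piH}.
\end{proof}

\section{Selmer groups and global duality argument}\label{duality}
\subsection{Zeta systems}
Write $H^j=H^j(G_S,V)$ and $H^1_f=H^1_f(\Q,V)$, and identify $V$ with its Tate dual by $e$. By purity, $V$ has no local cohomology at primes $q\neq p$. At $p$ only $H^1$ is nonzero, and $\exp^*$ identifies $H^1(\Q_p,V)/H^1_f(\Q_p,V)$ with a line $L\omega$. Poitou--Tate duality gives an exact sequence
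\begin{equation}\label{PT}
0\to H^1_f\to H^1\to L\omega\to(H^1_f)^\vee\to H^2\to0 .
\end{equation}
In particular $H^2$ is dual to $\ker(\loc_p)\subset H^1$. Put $n=\dim H^2$, so that $\dim H^1=n+1$. When $\dim H^1_f=1$, the sequence identifies, up to sign,
\begin{equation}\label{line}
{\det}^{-1}R\Gamma(G_S,V)=H^1_f\otimes H^1_f\otimes L\omega .
\end{equation}

Let $\Lambda=\CO[[X]]$ be the Iwasawa algebra of the cyclotomic $\Z_p$-extension, $\Lambda_0$ its localization at $(X)$, and $T\subset V$ a stable lattice. The complex $\mathbf C=R\Gamma(G_S,T\otimes\Lambda)\otimes\Lambda_0$ is represented by $[\Lambda_0^{n+1}\to\Lambda_0^n]$ in degrees $1$ and $2$. The signed maximal minors of the differential define a map $\det^{-1}\mathbf C\to H^1(\mathbf C)$.

\begin{definition}
A \emph{zeta system} consists of the following data:
\begin{itemize}
\item a class $\mathbf z\in H^1(G_S,T\otimes\Lambda)$;
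\item classes $\mathbf z_\ell\in H^1(G_{S\cup\{\ell\}},T\otimes\Lambda[G_\ell])$ for almost all primes $\ell$;
\item an element $\nu\in L[\Q^\times_{>0}]$ with nonzero augmentation $\nu_0$.
\end{itemize}
They are subject to three conditions.
\begin{itemize}
\item[(Z1)] The augmentation of $G_\ell$ sends $\mathbf z_\ell$ to $\mathbf P_\ell\,\mathbf z$, where $\mathbf P_\ell\in\Lambda$ and $\mathbf P_\ell(0)=1-a_\ell(f)/\ell+1/\ell$.
\item[(Z2)] Let $z_\ell\in H^1(\Q(\zeta_\ell)^+,T)$ be $\mathbf z_\ell$ modulo $X$. For every character $\chi$ of $G_\ell$, at the chosen place above $p$,
\[\sum_{\sigma\in G_\ell}\bar\chi(\sigma)\exp^*(\sigma z_\ell)=\chi(\nu)\,L^{(\ell)}(f,\bar\chi,k)\,\omega .\]
\item[(Z3)] In $H^1(\mathbf C)$, the class $\mathbf z$ is nonzero and is the image of a basis $\fz$ of $\det^{-1}\mathbf C$.
\end{itemize}
We write $z$ and $\fz_0$ for the reductions of $\mathbf z$ and $\fz$ modulo $X$.
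\end{definition}

\begin{theorem}\label{zeta}
Suppose that $f$ has a zeta system. Then $\dim H^1_f=1$ if and only if the root number is $-1$ and $y\neq0$. In that case $y$ spans $H^1_f$, and under \eqref{line},
\[\fz_0=\pm\nu_0\,\sfc\cdot y\otimes y\otimes\omega .\]
\end{theorem}

By (Z1) and (Z2), $\exp^*z=\nu_0L(f,k)\omega$. By (Z3), $z\neq0$ exactly when $n=0$. So if $L(f,k)\neq0$, then $n=0$ and $H^1_f=0$, and the theorem holds. \emph{For the rest of this section we assume $L(f,k)=0$.} Then $n=0$ implies $H^1_f=H^1=Lz$.

\subsection{The tame deformation}
Fix a regular $g$ and primes $\ell_i$ as in Subsection \ref{primes}. Let $u,x\in H^1$. The class $u\cup x\in H^2(G_S,L(1))$ has zero invariants away from $p$, so it vanishes. Choose a cochain $c$ on $G_S$ with $dc=u\cup x$, bilinearly in $u,x$ and independently of $g$. Put
\begin{equation}\label{height}
h_g(u,x)=c(g)+e\big(u(g),\,g(g-1)^{-1}x(g)\big)=-\sfp_g(u,x)+O(1).
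\end{equation}

Let $R=\CO[[X,t]]$ and let $B$ be an $R$-module of finite order. For large $i$, the rule $[a]\mapsto(1+t)^{\lambda_i(a)}$ makes $B$ a $\Lambda[G_{\ell_i}]$-module. The groups $H^j(G_{S\cup\{\ell_i\}},T\otimes B)$ have bounded order, by d\'evissage to $T/\varpi$. Their ultraproduct is therefore finite.

Now let $B$ be an $R$-module, finite and free over $\CO$, on which $X$ and $t$ are nilpotent. Take the inverse limit of these ultraproducts over the $B/p^mB$, invert $p$, and call the result $\sH^j(B)$. Inverse limits of finite groups are exact, so the $\sH^j$ have long exact sequences.

If $tB=0$, inflation gives $H^j(G_S,V\otimes B)=\sH^j(B)$. Indeed, at finite level the cone of inflation is computed by $\ell^{-1}\phi-1$ on $T\otimes B/p^m$, and in the limit it is killed by a power of $\alpha(g)$. It follows that $\sH^0(B)=0$ for every $B$.

Let $\beta:H^1\to H^2$ be the connecting map of $R/(X,t^2)$. It is cup product with $\pm\lambda$. Since $\lambda$ is trivial on the decomposition group at $p$, a class $Z\in\sH^1(R/(X,t^2))$ localizes to $Z_p+tZ_p'$ with $Z_p,Z_p'\in H^1(\Q_p,V)$.

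\begin{lemma}\label{reciprocity}
Let $u,x\in H^1$.
\begin{itemize}
\item[\textup{(i)}] If $Z\in\sH^1(R/(X,t^2))$ lifts $u$, the local Tate pairing satisfies $\langle Z_p',x\rangle_p=\pm h_g(u,x)$.
\item[\textup{(ii)}] If $\loc_px=0$, the Poitou--Tate pairing satisfies $\langle\beta(u),x\rangle=\pm h_g(u,x)$.
\end{itemize}
\end{lemma}
\begin{proof}
Clear denominators, which are independent of $i$, and work modulo $p^m$ with $i$ large. On $G_{\Q_\ell}$ we have $x=d\xi_\ell$ with $\xi_\ell=(\phi-1)^{-1}x(\phi)$. So $c+u\cup\xi_\ell$ is an unramified cocycle. By local class field theory and \eqref{lambda},
\begin{equation}\label{inv}
\mathrm{inv}_\ell\big(\lambda\cup(c+u\cup\xi_\ell)\big)=\pm(c+u\cup\xi_\ell)(\phi),
\end{equation}
and this tends to $\pm h_g(u,x)$.

(i) Represent $Z$ by $u+tZ'$, so that $dZ'=\pm\lambda\cup u$. Then $Z'\cup x\pm\lambda\cup c$ is a global $2$-cocycle, and its local invariants sum to zero. At $\ell$ it is cohomologous to $\pm\lambda\cup(c+u\cup\xi_\ell)$. At $p$ its invariant is $\langle Z'_p,x\rangle_p$. At the other places of $S$ and at $\infty$, the character $\lambda$ is trivial and $x$ is a coboundary. Elsewhere everything is unramified.

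(ii) Write $x=d\xi_v$ on the decomposition group of each $v\in S\cup\{\ell,\infty\}$. If $\theta$ is a $2$-cocycle and $\theta\cup x=d\kappa$, then the pairing of $\theta$ with $x$ is $\pm\sum_v\mathrm{inv}_v(\kappa-\theta\cup\xi_v)$. For cochains inflated from $G_S$ the term at $\ell$ is unramified, so this is compatible with inflation. Take $\theta=\lambda\cup u$ and $\kappa=-\lambda\cup c$. Only $v=\ell$ contributes, and \eqref{inv} applies.
\end{proof}

The $\mathbf z_{\ell_i}$ define compatible classes $\mathbf Z\in\sH^1(R/(X^a,t^b))$ for all $a,b$. By (Z1), $\mathbf Z$ modulo $t$ equals $\mathbf P\mathbf z$, where $\mathbf P\in\Lambda$ and $\mathbf P(0)=\alpha(g)$. Let $Z$ be $\mathbf Z$ modulo $(X,t^2)$.

\begin{lemma}\label{derivative}
We have $\exp^*Z_p'=\pm\nu_0\,\Theta'(g)\,\omega$.
\end{lemma}
\begin{proof}
Work in the group ring of the quotient $\Z/p^i$ of $G_\ell$, in whose fixed field $p$ splits completely. Write $\exp^*\loc_p(z_\ell)=\theta_\ell\,\omega$. The coefficients of $\theta_\ell$ lie in the image of $H^1(\Q_p,T)$, so they are bounded. The element $\tau_\ell=\sum_a\zeta_\ell^a[a]$ has coefficients in $\Z_p$ and augmentation $-1$. By (Z2) and \eqref{interpolation}, $\tau_\ell\theta_\ell=\nu\,\Theta_\ell(f)$, and both $\theta_\ell$ and $\Theta_\ell(f)$ have augmentation zero. Apply the Leibniz rule.
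\end{proof}

\subsection{Descent}
By (Z3) the differential of $\mathbf C$ has rank $n$. So there are bases $\mathbf u_1,\dots,\mathbf u_n,\mathbf u$ in degree $1$ and $\mathbf v_1,\dots,\mathbf v_n$ in degree $2$ such that
\[d\mathbf u_j=X^{r_j}\mathbf v_j\ \ (r_j\geq1),\qquad d\mathbf u=0 .\]
Rescale $\mathbf u$ so that these bases give $\fz$. Then $\mathbf z=\pm X^r\mathbf u$ with $r=\sum r_j$. The reductions $u_1,\dots,u_n,u$ form a basis of $H^1$.

Fix a nonzero $x\in H^1_f$, with $\loc_px=0$ if $n\geq1$. If $\dim H^1_f=1$, define $\kappa\in L^\times$ by $\fz_0=\kappa\,x\otimes x\otimes\omega$. Otherwise put $\kappa=0$.

\begin{proposition}\label{descent}
If $g$ is regular and $h_g(u,x)\neq0$, then $\nu_0\,\Theta'(g)=\pm\alpha(g)\,\kappa\,h_g(x,x)$.
\end{proposition}
\begin{proof}
Write $\alpha=\alpha(g)$ and $h=h_g$. By Lemma \ref{derivative} we must compute $\exp^*Z_p'$.

Suppose $n=0$. Then $\langle\omega,x\rangle_p\neq0$, and \eqref{line} says that $z=\pm\kappa\langle\omega,x\rangle_p\,x$. The class $Z$ lifts $\alpha z$. Lemma \ref{reciprocity}(i) gives
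\[\nu_0\Theta'(g)\langle\omega,x\rangle_p=\pm\alpha\kappa\langle\omega,x\rangle_p\,h(x,x),\]
as required.

Suppose $n\geq1$. Then $\mathbf Z$ vanishes modulo $(X^r,t)$. So modulo $(X^r,t^3)$ it equals $t\mathbf Z_1$ for a unique $\mathbf Z_1\in\sH^1(R/(X^r,t^2))$. Let $z_1\in H^1$ be the reduction of $\mathbf Z_1$. Then $Z_p'=\loc_pz_1$. Also $z_1$ lifts modulo $(X,t^2)$ and $\loc_px=0$, so Lemma \ref{reciprocity}(i) gives
\begin{equation}\label{first}
h(z_1,x)=0 .
\end{equation}

If $n\geq2$, then $\kappa=0$ and every $r_j$ is less than $r$. A class of $H^1$ that lifts modulo $X^r$ is then a multiple of $u$. So $z_1\in Lu$, and \eqref{first} forces $z_1=0$. If $n=1$ and $H^1_f=H^1$, then $\kappa=0$ and $\exp^*z_1=0$. In both cases we are done.

There remains the case $n=1$ and $H^1_f=Lx$. Choose $x'\in H^1$ with $\exp^*x'=\omega$. Scale $\mathbf u_1$ and $\mathbf v_1$ together so that the reduction of $\mathbf v_1$ pairs to $1$ with $x$. Then \eqref{line} says that
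\begin{equation}\label{wedge}
u_1\wedge u=\pm\kappa\,x\wedge x' .
\end{equation}

Write $z_1=b_1u_1+bu$. Modulo $(X^{r+1},t^2)$, the class $\mathbf Z$ comes from the ideal $J=(X^r,t)$ of $R/(X^{r+1},t^2)$. Consider the exact sequence
\[0\to\CO\cdot X^rt\to J\to\CO\cdot X^r\oplus(\Lambda/X^r)\cdot t\to0 .\]
Its restriction to the first summand is the extension $R/(X,t^2)$. Its restriction to the second is the extension $\Lambda/X^{r+1}$. The image of $\mathbf Z$ in the quotient is $(\pm\alpha u,\ \mathbf Z_1\bmod t)$, and the connecting map kills it. Hence $b_1\mathbf v_1=\pm\alpha\beta(u)$ in $H^2$. By Lemma \ref{reciprocity}(ii), $b_1=\pm\alpha\,h(u,x)$.

As $h(u,x)\neq0$, equation \eqref{first} now determines $b$. Contracting \eqref{wedge} with $h(\cdot,x)$, we get
\[z_1=\pm\alpha\big(h(u_1,x)\,u-h(u,x)\,u_1\big)=\pm\alpha\kappa\big(h(x,x)\,x'-h(x',x)\,x\big).\]
Applying $\exp^*$ finishes the proof.
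\end{proof}

\begin{proof}[Proof of Theorem \ref{zeta}]
If the root number is $+1$, set $y=0$ and $\sfc=1$ in this proof. Take $\sigma_0$ and $\xi$ from Lemma \ref{Chebotarev}(i). On $V$ the operator $\xi$ is invertible and has trace zero, so $e(\xi^{-1}\cdot,\cdot)$ is symmetric and nondegenerate. For $x_1,x_2\in H^1(\Q'/E,V)$ and $g_0\in\Gal(\Q'/F_2)$, put
\[Q_{x_1x_2}(g_0)=e\big(\xi^{-1}x_1(g_0),x_2(g_0)\big).\]
By Lemma \ref{Chebotarev}(ii), this embeds $\mathrm{Sym}^2H^1(\Q'/E,V)$ into a ring of functions of $g_0$ that is a polynomial ring, hence a domain.

The elements $g_j=g_0\sigma_0^{j!}$ tend to $g_0$. They are regular for large $j$, and
\[j!\cdot\sfp_{g_j}(x_1,x_2)\longrightarrow Q_{x_1x_2}(g_0).\]
If $Q_{ux}(g_0)\neq0$, then \eqref{height} shows that $h_{g_j}(u,x)\neq0$ for large $j$. Propositions \ref{tameGZ} and \ref{descent} then give
\[\kappa\,\sfp_{g_j}(x,x)=\pm\nu_0\sfc\,\sfp_{g_j}(y,y)+O(1).\]
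Multiply by $j!$ and pass to the limit, in which the error term disappears. For every $g_0$ we obtain
\[Q_{ux}\cdot(\kappa Q_{xx}-\nu_0\sfc\,Q_{yy})\cdot(\kappa Q_{xx}+\nu_0\sfc\,Q_{yy})=0 .\]
Since $u$ and $x$ are nonzero, $\kappa\,x\otimes x=\pm\nu_0\sfc\,y\otimes y$. By definition $\kappa\neq0$ exactly when $\dim H^1_f=1$. All the assertions follow.
\end{proof}

\section{Elliptic units and the $p$-converse}
We return to a self-dual character $\psi$, of conductor $\ff$, and to the notation of Subsection \ref{main results}. The ideal $\ff$ is stable under conjugation and divisible by the primes ramified in $\CK$. So $N\geq3$, and $\psi$ is ramified at every prime above $N$.

\subsection{Iwasawa theory for elliptic units}
Fix an ideal $\fa\neq\CO_\CK$ prime to $6p\ff$. Consider the norm-compatible elliptic units ${}_\fa z_{p^\infty\ff}$ and ${}_\fa z_{p^\infty\ff\ell}$ of \cite[15.4--15.6]{Ka}. Twist them by $\gamma\otimes(\zeta_{p^n})_n^{\otimes(k-1)}$, corestrict, and apply Shapiro's lemma. This gives classes $\mathbf z$ and $\mathbf z_\ell$ for the lattice $T$. It also gives a class $\mathbf z^{(2)}$ over the Iwasawa algebra $\Lambda^{(2)}$ of the $\Z_p^2$-extension of $\CK$, which specializes to $\mathbf z$.

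Put $\nu_\fa=N\fa-\psi(\fa)\sigma_\fa$. Its augmentation $\nu_{\fa,0}$ is nonzero, since $|\psi(\fa)|=N\fa^{1/2}$. We use three known results.

\begin{theorem}\label{units}
\begin{itemize}
\item[\textup{(i)}] \textup{(Norm relation.)} Condition \textup{(Z1)} holds, with $\mathbf P_\ell=\prod_{\mathfrak l\mid\ell}(1-\psi(\mathfrak l)^{-1}\sigma_{\mathfrak l}^{-1})$.
\item[\textup{(ii)}] \textup{(Kato.)} The class $\mathbf z$ is not $\Lambda$-torsion. For every character $\chi$ of $G_\ell$,
\[\sum_{\sigma\in G_\ell}\bar\chi(\sigma)\exp^*(\sigma z_\ell)=\chi(\nu_\fa)\,\frac{L^{(p\ell)}(f,\bar\chi,k)}{\Omega}\,\omega .\]
\item[\textup{(iii)}] \textup{(Johnson-Leung--Kings.)} Over $\mathrm{Frac}\,\Lambda^{(2)}$, the complex $R\Gamma(G_{\CK,S},\CO\gamma(k)\otimes\Lambda^{(2)})$ is a line in degree $1$. The element $\nu_\fa^{-1}\mathbf z^{(2)}$ of this line is a $\Lambda^{(2)}$-basis of the inverse determinant of the complex.
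\end{itemize}
\end{theorem}

Part (i) is the Euler system relation \cite[\S3.2]{JK}. For $k=1$, the formula in (ii) is \cite[Proposition 15.9]{Ka}. In general, (ii) follows from \cite[Theorem 12.5 and (15.16.1)]{Ka} applied to $\psi_0$ and its twists by $\chi$; see \cite[\S5.4]{FW}, where this deduction is credited to Loeffler.

Part (iii) is a twist of \cite[Theorem 5.2]{JK}, which holds for every $p$; it is also the input of \cite{BF}. Its statement is the same whether or not the primes dividing $\ff$ are inverted. Indeed $\psi$ is ramified there, so the local terms at those prime to $p$ are pseudo-null.

The map given by maximal minors commutes with base change. So (iii) specializes to (Z3), and the elliptic units form a zeta system with
\[\nu_0=\nu_{\fa,0}\,P_p/\Omega .\]
Specializing (iii) further, we see that
\begin{equation}\label{basis}
\nu_{\fa,0}^{-1}\,\fz_0\ \text{ is an $\CO$-basis of }\ {\det}^{-1}R\Gamma(G_S,T).
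\end{equation}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{main}]
Everything except \eqref{TNC} follows from Theorem \ref{zeta}. Suppose the Selmer rank is $1$. By that theorem and \eqref{basis}, the lattice $\det^{-1}R\Gamma(G_S,T)$ is generated by
\begin{equation}\label{generator}
P_p\cdot(\sfc/\Omega)\cdot y\otimes y^*\otimes\omega .
\end{equation}

We compute the same lattice by duality. As $T$ is induced from $\CK$, the real place contributes nothing, even for $p=2$. The integral form of \eqref{PT} is
\begin{multline*}
0\to H^1_f(\Q,T)\to H^1(G_S,T)\to\varpi^{n_p}\CO\omega\to\Sel(A^*)^\vee\\
\to H^2(G_S,T)\to\bigoplus_{q\in S}H^0(\Q_q,A^*)^\vee\to H^0(\Q,A^*)^\vee\to0,
\end{multline*}
where $\vee$ is now the Pontryagin dual. The torsion submodule of $H^1_f(\Q,T)$ is $H^0(\Q,A)$. The module $\Sel(A^*)^\vee$ has torsion submodule $\Sha^\vee$ and free quotient $\Hom(H^1_f(\Q,T^*),\CO)$.

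Let $x$ and $x^*$ generate $H^1_f(\Q,T)$ and $H^1_f(\Q,T^*)$ modulo torsion. Taking determinants shows that the lattice is generated by $\varpi^{m}\,x\otimes x^*\otimes\omega$, with
\[m=\len\Sha+n_p+\sum_{q\in S}\len H^0(\Q_q,A^*)-\len H^0(\Q,A)-\len H^0(\Q,A^*).\]
Comparison with \eqref{generator} gives \eqref{TNC}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{almost all}]
We use the change of root number along the anticyclotomic line, as in \cite[\S\S5.3--5.5]{FW}. The $p$-adic avatars of the characters in question differ by characters of the ring class group of conductor $Mp^\infty$. This group is the product of $\Z_p$ and a finite group. So they lie in finitely many families of twists by characters of the anticyclotomic $\Z_p$-extension. Fix one family, and a member $\psi$ with root number $-1$.

Choose an everywhere unramified Hecke character $\eta$ of type $(m,-m)$, $m>0$, whose avatar factors through that extension. The characters $\psi\eta^{2j}$ have the same conductor and the same finite local root numbers as $\psi$. The Archimedean root number $i^{-|2k-1-4mj|}$ changes sign once $4mj>2k-1$. So for large $j$ the conjugate of $\psi\eta^{2j}$ is self-dual with root number $+1$.

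Greenberg \cite{Gr} proved that among self-dual characters of bounded conductor and root number $+1$, only finitely many have central value zero. By the paragraph after Theorem \ref{zeta}, we therefore have $H^2=0$ for some member of the family. The formation of $H^2$ commutes with specialization. So the Iwasawa module $H^2$ of the family is torsion, and $H^2=0$ for all but finitely many members. By the same paragraph, such a member has Selmer rank $1$ if its root number is $-1$. Now apply Theorem \ref{main}.
\end{proof}

\end{document}
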